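\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{Growth in nilpotent-by-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Helfgott--Lindenstrauss conjecture with a power saving for all finite groups with nilpotent commutator subgroup, and for all metabelian groups. The constants do not depend on the group. In particular, we obtain a product theorem for triangular matrices of any size over any finite commutative ring.
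\end{abstract}
\maketitle

\section{Introduction}

Helfgott's product theorem \cite{Hel08} says that a generating set $A$ of $\mathrm{SL}_2(\mathbb F_p)$ which is not too large satisfies $|A^3|>|A|^{1+\epsilon}$. Breuillard, Green and Tao \cite{BGT11} and Pyber and Szab\'o \cite{PS16} extended it to finite simple groups of Lie type of bounded rank. In a general group there are two reasons for a set not to grow: finite subgroups and nilpotent subgroups. Helfgott and Lindenstrauss conjectured that there are no others, and this was proved qualitatively in \cite{BGT12}: if $|A^3|\le K|A|$, then $A$ is covered by $O_K(1)$ cosets of a finite-by-nilpotent subgroup. For solvable groups of bounded derived length a result of this kind was obtained earlier by Tao \cite{Tao10}.

A product theorem concerns the range $K=|A|^\epsilon$, where any bound that is superpolynomial in $K$ is empty. The corresponding form of the conjecture, for a class of groups $\mathcal C$, reads as follows (see \cite{Hel15} for background). We call $A$ \emph{symmetric} if $A=A^{-1}$ and $1\in A$.

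\begin{conj}[Helfgott--Lindenstrauss, power-saving form]\label{HL}
For every $\delta>0$ there is $\epsilon>0$ with the following property. Let $G\in\mathcal C$, and let $A\subset G$ be a finite symmetric set with $|A^3|\le |A|^{1+\epsilon}$. Then there are subgroups $N\trianglelefteq H\le G$, with $N$ finite, such that
\begin{enumerate}
\item $H/N$ is nilpotent;
\item $A$ is covered by at most $|A|^\delta$ left cosets of $H$;
\item $|A^2\cap N|\ge |A|^{-\delta}|N|$.
\end{enumerate}
\end{conj}

Some restriction on $\mathcal C$ is needed. For instance, the set $\{-n,\dots,n\}^n\rtimes S_n$ in $\Z^n\rtimes S_n$ has tripling at most $3^n=|A|^{o(1)}$ and violates the conclusion. Examples of this type are due to Eberhard; see \cite{BT16}. Among solvable groups, the known cases are linear groups of bounded degree over a field. These were treated by Breuillard and Green over $\mathbb C$ \cite{BG11} and by Gill and Helfgott over $\mathbb F_p$ \cite{GH14}. Eberhard, Murphy, Pyber and Szab\'o \cite{EMPS} then dealt with $\mathrm{GL}_d$ over every field, with constants depending on $d$. As far as we know, the conjecture has been open already for affine groups of commutative rings and for wreath products of abelian groups. For the parallel problem on approximate subrings, see Krupi\'nski and Machado \cite{KM26}.

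We prove the following two theorems.

\begin{theorem}\label{main}
Conjecture \ref{HL} holds for the class of all finite groups whose commutator subgroup is nilpotent.
\end{theorem}

\begin{theorem}\label{meta}
Conjecture \ref{HL} holds for the class of all metabelian groups, finite or not. In this case one can also require $N\subset A^k$ with $k=k(\delta)$.
\end{theorem}

No bound on the nilpotency class is assumed in Theorem \ref{main}. So it applies to all finite supersolvable groups, and to invertible triangular $d\times d$ matrices over a finite commutative ring $R$, uniformly in both $d$ and $R$. We do not treat general solvable groups, nor do we obtain the bound $K^{O(1)}$ when $K$ is much smaller than a power of $|A|$.

Let us outline the argument. An extremal problem for entropy lets us pass to a large part of $A^2$ carrying a measure which escapes \emph{every} proper subgroup of the group it generates with probability at least $2^{-12}$. The abelianization $T$ of this group acts on the chief factors inside the commutator subgroup through characters with values in finite fields. We have no control over the number, the sizes or the characteristics of these fields. If $A$ takes few values on a set of characters, we pass to their common kernel, which acts nilpotently on the corresponding factors. If it takes many values, a sum-product theorem (Theorem \ref{SP}) shows that a bounded power of $A$ covers a large product of the factors.

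To repeat this step we need the kernel of the part already covered to be robustly generated in its turn. We deduce this from the linearity test of Blum, Luby and Rubinfeld \cite{BLR93}. The test also separates the covered factors from the others, and this gives Theorem \ref{meta}. For Theorem \ref{main} we show in addition that only boundedly many terms of the lower central series matter, and we reach the central factors of $N$ with commutators.

Three further techniques are borrowed. Gluing the local factors of a ring by conditioning on one coordinate after another goes back to Bourgain \cite{Bou08}, and was developed for quotients of rings of integers by Tang and Zhang \cite{TZ23}. The count of trees in Lemma \ref{tree} is a form of the lex game \cite{FRR06}. The extremal argument in Lemma \ref{spread} is in the spirit of \cite{GGMT25}.

Throughout, $\HH$ is Shannon entropy, $h(p)=-p\log p-(1-p)\log(1-p)$, and logarithms are natural. We use freely the Pl\"unnecke--Ruzsa inequality, Ruzsa's covering lemma \cite{TV06}, and the bound $|A^j|\le K^{j-2}|A|$ for $j\ge3$ and symmetric $A$ with $|A^3|\le K|A|$ \cite{Hel15}.

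\section{Sum-product in Products of Finite Fields}\label{secSP}

In this section we prove Theorem \ref{SP}, the only source of growth in the paper.

Let $T$ be a finitely generated abelian group and $B\subset T$ a finite symmetric set. Let $R_k\subset\Z[T]$ be the set of sums of at most $k$ elements $\pm t$ with $t\in B^k$. Then $R_a+R_b\subset R_{a+b}$ and $R_aR_b\subset R_{2ab}$. For a maximal ideal $\fm$ of $\Z[T]$ the field $F_\fm=\Z[T]/\fm$ is finite. For a finite set $S$ of maximal ideals put
\[
F_S=\prod_{\fm\in S}F_\fm,\qquad w(S)=\log|F_S|.
\]
Let $\pi_S:\Z[T]\to F_S$ be the natural surjection, and let $T_S=\{t\in T:\pi_S(t)=1\}$.

A probability measure on a group is \emph{$\eta$-spread} if every left coset of every proper subgroup has mass at most $1-\eta$. A probability measure on a module is \emph{$\eta$-spread} if every proper submodule has mass at most $1-\eta$.

\begin{theorem}\label{SP}
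Given $0<\alpha,\eta<1$ and $M\ge1$ there is $k$ such that the following holds for all $L>0$. Suppose $B$ supports an $\eta$-spread measure $\nu$ on $T$, and $\Sigma$ is a finite set of maximal ideals with
\[
\log|\pi_\Sigma(B)|\ge\alpha L,\qquad \log|\pi_\Sigma(R_k)|\le ML .
\]
Then there is $S\subset\Sigma$ with $w(S)\ge\alpha L/2$ and $\pi_S(R_k)=F_S$.
\end{theorem}

We use the theorem of Bourgain, Katz and Tao in the following form.

\begin{thmx}[\cite{TV06}, Theorem 2.55]\label{BKT}
There is an absolute constant $C$ with the following property. Let $W$ be a finite nonempty subset of a field with $|W+W|,|WW|\le K|W|$. Then either $|W|\le CK^C$, or there are a subfield $F'$ and $\xi\ne0$ with $|F'|\le CK^C|W|$ and $|W\setminus\xi F'|\le CK^C$.
\end{thmx}

\subsection{One field}

\begin{lemma}\label{local}
There is an absolute constant $0<c<1$ such that the following holds. Let $m\ge2$ and let $F$ be a finite field with $|F|>m^{11/10}$. Let $D=C_1C_2+C_3$ and $D'=C_1'C_2'+C_3'$, where the $C_i,C_i'\subset F$ have $m$ elements each. Let $Z,Z',\beta$ be independent, with $Z,Z'$ uniform on $D,D'$ and $\beta\in F^*$. Assume $\mathbb P(\beta\in\xi F')\le1-\eta$ for all $\xi\in F$ and all proper subfields $F'$. Then
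\[
\HH(Z+\beta Z'\mid\beta)\ge(1+c\eta)\log m .
\]
\end{lemma}

\begin{proof}
For each value of $\beta$ the entropy is at least $\log\max(|D|,|D'|)\ge\log m$. So we may assume $|D|,|D'|\le Km$ with $K=m^c$, and it suffices to show that the entropy is at least $(1+c)\log m$ with probability at least $\eta$. Fix a nonzero $c_2\in C_2$.

Suppose first that $m\ge m_0$, a large absolute constant, and that $c$ is small. Put $W=C_1\setminus\{0\}$. Since $|WC_2|\le Km$ and $|c_2W+C_3|\le Km$, we have $|WW|,|W+W|\le4K^2|W|$. Theorem \ref{BKT} gives a subfield $F_1$ with $|F_1|\le m^{1.01}$ and a dilate $E=\xi F_1$ with $|c_2W\cap E|\ge m/3$. Every coset of $E$ meeting $C_3$ contains at least $m/3$ points of $D$, so there are at most $3K$ such cosets. By Ruzsa's covering lemma $C_1C_2$ lies in at most $K$ translates of $C_3-C_3$. Hence $D$ meets at most $27K^4\le m^{0.01}$ cosets of $E$. Define $E'=\xi'F_2$ for $D'$ in the same way. For fixed $\beta$,
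\begin{align*}
\HH(Z+\beta Z')&\ge\HH(Z\mid Z+E)+\HH(Z'\mid Z'+E')-\log|E\cap\beta E'|\\
&\ge1.98\log m-\log|E\cap\beta E'| .
\end{align*}
The intersection is zero or a dilate of $F_1\cap F_2$. If $F_1\ne F_2$, it has at most $m^{0.505}$ elements. If $F_1=F_2$, it is zero unless $\beta\in\xi\xi'^{-1}F_1$, and $F_1$ is a proper subfield. In both cases the entropy is at least $1.4\log m$ with probability at least $\eta$.

Now let $m<m_0$, and decrease $c$ so that $m^{1+c}<m+1$ in this range. Then $|D|=m$, so all translates $c_2x+C_3$ with $x\in C_1$ equal $D$. Thus $D$ is a coset of an additive subgroup $E$. Likewise $D'$ is a coset of some $E'$. The entropy is $\log|E+\beta E'|\ge\log 2m$ unless $\beta E'=E$. Such $\beta$ lie in one dilate of the subfield $\{x:xE\subset E\}$, which has at most $m<|F|$ elements.
\end{proof}

\subsection{Trees}
Let $F_1,\dots,F_n$ be finite fields and $d=(d_1,\dots,d_n)$ a vector of positive integers. A \emph{$d$-tree} is a nonempty subset of $\prod F_i$ in which, for every $i$, each prefix $(x_1,\dots,x_{i-1})$ that occurs is followed by exactly $d_i$ values of $x_i$. We call these values its children.

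\begin{lemma}\label{tree}
Let $X\subset\prod F_i$ be nonempty and $r\ge1$. The $r$-fold sumset $rX$ contains a $d$-tree with $\sum\log d_i\ge\log|X|-\frac1r\log|rX|$.
\end{lemma}

\begin{proof}
Let $\mathcal D(X)$ be the set of $d$ for which $X$ contains a $d$-tree, and let $X_a$ be the fibre of $X$ over $x_1=a$. Then $(d_1,d')\in\mathcal D(X)$ if and only if $d'\in\mathcal D(X_a)$ for at least $d_1$ values of $a$. By induction on $n$ this gives
\[
|\mathcal D(X)|=\sum_a|\mathcal D(X_a)|=|X|.
\]
Since $(X+X')_{a+a'}\supset X_a+X'_{a'}$, it also shows that the coordinatewise maximum of an element of $\mathcal D(X)$ and an element of $\mathcal D(X')$ lies in $\mathcal D(X+X')$. So the maximum maps $\mathcal D(X)^r$ to $\mathcal D(rX)$, and its fibre over $d$ has at most $(\prod d_i)^r$ elements. Hence $|X|^r\le|rX|\max_{d\in\mathcal D(rX)}(\prod d_i)^r$.
\end{proof}

\subsection{Proof of Theorem \ref{SP}}
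Write $F_\Sigma=F_1\times\dots\times F_n$ and $X_j=\pi_\Sigma(R_j)$. Put $\tau=c\eta\alpha/10$, $r=\lceil M/\tau\rceil$ and $g(j)=7r^2j^2$. Let $k$ be the $r$-th iterate of $g$ at $1$. Among the earlier iterates there is $j$ with $\log|X_{g(j)}|\le\log|X_j|+\tau L$. By Lemma \ref{tree}, $X_{rj}$ contains a $d$-tree for which $v=\sum\log d_i$ satisfies
\begin{equation}\label{vol}
v\ge(\alpha-\tau)L,\qquad \log|X_{g(j)}|\le v+2\tau L .
\end{equation}
Let $S=\{i:|F_i|\le d_i^{11/10}\}$.

Construct three random elements $x^{(1)},x^{(2)},x^{(3)}$ of the tree one coordinate at a time. At step $i$, let $C_1,C_2,C_3$ be the sets of children of the three prefixes. Choose $Z_i$ uniformly in $C_1C_2+C_3$, and then choose children with $x_i^{(1)}x_i^{(2)}+x_i^{(3)}=Z_i$. Let $Z'$ come from an independent run, and let $b$ be independent with law $\nu$. Then $Z+bZ'\in X_{g(j)}$.

The image of $T$ generates the ring $F_i$, so the image of $b$ in $F_i$ satisfies the hypothesis of Lemma \ref{local}. Apply the chain rule, conditioning the $i$-th coordinate on $b$ and on all six prefixes of length $i-1$. We get
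\[
\log|X_{g(j)}|\ge\HH(Z+bZ'\mid b)\ge v+c\eta\sum_{i\notin S}\log d_i .
\]
By \eqref{vol} the last sum is at most $\alpha L/5$. Therefore $w(S)\ge\sum_{i\in S}\log d_i\ge\alpha L/2$.

Let $i\in S$, $q=|F_i|$, and let $C_1,\dots,C_6\subset F_i$ have $d_i$ elements each. For a nontrivial additive character $\psi$ we have $|\sum_{x\in C_1,y\in C_2}\psi(xy)|\le q^{1/2}d_i$. As $q(q^{1/2}/d_i)^3<1$, Fourier inversion gives $C_1C_2+C_3C_4+C_5C_6=F_i$. So we can choose six elements of the tree, coordinate by coordinate, such that $x^{(1)}x^{(2)}+x^{(3)}x^{(4)}+x^{(5)}x^{(6)}$ takes prescribed values on $S$. This element lies in $X_k$. \qed

\section{Reduction to a Spread Set}

Here we replace the given set by one that generates robustly, and we state the theorem on modules from which the main results follow. Put $\eta_0=2^{-12}$.

\begin{lemma}\label{spread}
Let $A$ be a finite symmetric subset of any group, with $|A^2|\le K|A|$. There is a subgroup $\Gamma$ with $|A^2\cap\Gamma|\ge K^{-3}|A|$ such that $A^2\cap\Gamma$ supports an $\eta_0$-spread measure on $\Gamma$.
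\end{lemma}

\begin{proof}
Among random triples $(x_1,x_2,x_3)$ in $A^2$ with $x_1x_2x_3=1$, choose one maximizing
\[
\Phi=\HH(x_1,x_2,x_3)-\tfrac35\sum_i\HH(x_i).
\]
Taking $x_1,x_2$ independent and uniform in $A$ shows that $\Phi\ge\frac15\log|A|-\frac35\log K$. Any two of the variables determine the third, so $\Phi\le\frac1{15}\sum\HH(x_i)$. Hence some $\HH(x_i)$ is at least $\log|A|-3\log K$. Let $\Gamma$ be generated by all values of the three variables.

Let $\Gamma'<\Gamma$ be proper. Let $\iota_i$ be the indicator of $x_i\notin\Gamma'$, and put $\iota=(\iota_1,\iota_2,\iota_3)$, $p_i=\mathbb P(\iota_i=1)$ and $p=\mathbb P(\iota\ne0)>0$. The vector $\iota$ never has exactly one nonzero entry. Therefore $\sum p_i\ge2p$ and $\HH(\iota)\le h(p)+p\log4$. By concavity $h(p_i)\ge(p_i/p)h(p)$.

Conditioning on $\iota$ lowers $\HH(x_1,x_2,x_3)$ by $\HH(\iota)$ and lowers $\HH(x_i)$ by at least $h(p_i)$. It cannot increase the average value of $\Phi$. So
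\[
\tfrac65h(p)\le h(p)+p\log 4,
\]
and $h(p)\ge p\log(1/p)$ gives $p\ge2^{-10}$. Let $\mu$ be $\frac12\delta_1$ plus $\frac16$ times the sum of the laws of the $x_i$. Then $\mu(\Gamma')\le1-p/3$, and every other coset of $\Gamma'$ has mass at most $\frac12$.
\end{proof}

For subgroups $M'\le M$, let $A^j[M/M']$ be the image of $A^j\cap M$ in $M/M'$, and put $a(M/M')=\log(|A^2\cap M|/|A^2\cap M'|)$.

\begin{lemma}\label{count}
If $A$ is symmetric, $|A^3|\le K|A|$ and $j\ge2$, then
\[
|A^j\cap M|\le K^{j-1}|A^2\cap M|,\qquad \log|A^j[M/M']|=a(M/M')+O(j\log K).
\]
\end{lemma}

\begin{proof}
If $A$ meets $n$ left cosets of $M$, then $|A|\le n|A^2\cap M|$ and $n|A^j\cap M|\le|A^{j+1}|$. This gives the first claim. The second follows from it, because
\[
|A^j\cap M|\le|A^j[M/M']|\,|A^{2j}\cap M'|,\qquad |A^j[M/M']|\,|A^2\cap M'|\le|A^{j+2}\cap M|.\qedhere
\]
\end{proof}

From now on the set in Conjecture \ref{HL} is called $A_0$. We may assume $\delta<1$ and $L=\log|A_0|>0$. Apply Lemma \ref{spread} to $A_0$ and put $A=A_0^2\cap\Gamma$. Then $A$ is symmetric, generates $\Gamma$, supports an $\eta_0$-spread measure $\mu$, and
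\begin{equation}\label{setting}
|A|\le e^{(1+\epsilon)L},\qquad |A^3|\le e^{5\epsilon L}|A| .
\end{equation}
Let $P=[\Gamma,\Gamma]$ and $T=\Gamma/P$. Let $B$ and $\nu$ be the images of $A$ and $\mu$ in $T$. The set $A_0$ meets at most $|A_0^3|/|A|\le e^{4\epsilon L}$ left cosets of $\Gamma$, and its intersection with each lies in a translate of $A$. So we have:
\begin{equation}\label{cosets}
\begin{minipage}{0.85\textwidth}
if $B$ meets at most $e^{\alpha L}$ cosets of $T'\le T$, then $A_0$ is covered by $e^{(\alpha+4\epsilon)L}$ left cosets of the preimage of $T'$ in $\Gamma$.
\end{minipage}
\end{equation}

All parameters below are ultimately functions of $\delta$, and $\epsilon$ is chosen last. A quantity is \emph{bounded} if it is bounded in terms of the parameters other than $\epsilon$. It is \emph{negligible} if it is $O(\epsilon L)$ with a bounded constant. In particular $|A^j|\le e^{2L}$ for bounded $j$.

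Except in \S\ref{secmeta}, we assume that $P$ is finite and nilpotent. A \emph{section} is a pair $M'\le M$ of normal subgroups of $\Gamma$ contained in $P$, written $X=M/M'$. Its \emph{defect} is
\[
\df(X)=\log|X|-a(X).
\]
The defect is additive along a series. By Lemma \ref{count} it equals $\log(|X|/|A^j[X]|)\ge0$ up to a negligible error, for every bounded $j\ge2$.

A section centralized by $P$ is a $\Z[T]$-module, which we write additively. Since $P$ is nilpotent, it centralizes every chief factor of $\Gamma$ inside $P$, so each of these is isomorphic to some $F_\fm$. Let $\Supp X$ be the set of $\fm$ that occur in $X$. A finite module $V$ is the direct sum of its primary components $V_\fm$, and we put $V_S=\bigoplus_{\fm\in S}V_\fm$.

Let $g,g'$ be independent with law $\mu$. Then
\begin{equation}\label{comm}
\text{the law of $[g,g']$ in the module $P/[P,P]$ is $\eta_0^2$-spread.}
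\end{equation}
Indeed, if $U<P$ is a proper subgroup normal in $\Gamma$, then $\Gamma/U$ is not abelian. So $g$ avoids its centre with probability at least $\eta_0$, and then $g'$ avoids the centralizer of $g$ with probability at least $\eta_0$.

\begin{theorem}\label{module}
Given $0<\alpha,\eta<1$ and $j\ge2$ there is $k$ such that the following holds for small enough $\epsilon$. Let $V$ be a section centralized by $P$, and let $\Sigma\subset\Supp V$. Suppose the projection of $A^j[V]$ to $V_\Sigma$ supports an $\eta$-spread measure. Then there is $S\subset\Sigma$ with
\[
V_S\subset A^k[V],\qquad \log|\pi_{\Sigma\setminus S}(B)|\le\alpha L,
\]
such that $V_\fm$ has length at most $k$ for all $\fm\in S$.
\end{theorem}

\section{Two Propositions for Theorem \ref{module}}

The first proposition covers a quotient of a module. The second compares a quotient with the corresponding direct factor.

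\subsection{Covering a quotient}
Let $V$ be a finite $\Z[T]$-module and $Y\subset V$. Let $Y_k$ be the set of sums of at most $k$ elements $\pm ty$ with $t\in B^k$ and $y\in Y$. In this subsection $\eta\le\eta_0$, and $Y$ supports an $\eta$-spread measure $\rho$.

\begin{lemma}\label{inherit}
If $U$ is a submodule with $Y_j+U=V$, where $j\geq 1$, then $Y_{3j}\cap U$ supports an $(\eta/60)$-spread measure on $U$.
\end{lemma}

\begin{proof}
Let $Q=V/U$, and let $s:Q\to Y_j$ pick a representative of each class. Take independent $x,x'$ uniform in $Q$, $b$ with law $\nu$ and $y$ with law $\rho$. Write $\bar y$ for the class of $y$. The elements
\[
s(x)+s(x')-s(x+x'),\qquad bs(x)-s(bx),\qquad y+s(x)-s(\bar y+x)
\]
lie in $Y_{3j}\cap U$. We claim that the average of their three laws is as required.

If not, there is a proper submodule $U'<U$ which each of them misses with probability less than $\theta=\eta/20$. By Lemma \ref{BLR} there is an additive map $g:Q\to V/U'$ which agrees with $s$ modulo $U'$ outside a proportion $2\theta$ of $Q$. Then $\mathbb P(bg(x)\ne g(bx))<5\theta$. For fixed $b$ the map $x\mapsto bg(x)-g(bx)$ is additive, so it vanishes either everywhere or on at most half of $Q$. Hence the subgroup of $T$ commuting with $g$ has mass greater than $1-10\theta$, and so equals $T$.

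Thus $g(Q)$ is a submodule of $V/U'$. The third element shows that $y\equiv g(\bar y)\pmod{U'}$ with probability greater than $1-5\theta$. As $\rho$ is $\eta$-spread, $g(Q)=V/U'$. This is impossible, since $|Q|<|V/U'|$.
\end{proof}

Note that the constant $\eta/60$ does not depend on $j$ or $U$.

\begin{proposition}\label{cover}
Given $\alpha,\eta,M$ there is $k$ such that, if $\log|Y_k|\le ML$, then for some $S\subset\Supp V$ the set $Y_k$ projects onto $V_S$ and $\log|\pi_{\Supp V\setminus S}(B)|\le\alpha L$.
\end{proposition}

\begin{proof}
For $y\in Y$ let $J(y)=\{\fm:y_\fm\ne0\}$. If $ry=0$ then $r\in\fm$ for all $\fm\in J(y)$. Hence $|\pi_{J(y)}(R_k)|\le|R_ky|\le e^{ML}$. Each $\fm\in\Supp V$ lies in $J(y)$ with $\rho$-probability at least $\eta$. By Lemma \ref{shearer},
\[
\log|\pi_{\Supp V}(R_k)|\le ML/\eta .
\]
Let $k_1$ be given by Theorem \ref{SP} for $\alpha,\eta,M/\eta$. We will take $k\ge k_1$.

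Start with $U=V$ and $j=1$. Suppose $Y_j+U=V$. If $\log|\pi_{\Supp U}(B)|\le\alpha L$, we stop and take $S=\Supp V\setminus\Supp U$. Otherwise Theorem \ref{SP} gives $S'\subset\Supp U$ with $w(S')\ge\alpha L/2$ and $\pi_{S'}(R_{k_1})=F_{S'}$. For each $\fm\in S'$ fix a surjective module map $\lambda_\fm:U\to F_\fm$. By Lemma \ref{inherit} and averaging there is $z\in Y_{3j}\cap U$ such that $S''=\{\fm\in S':\lambda_\fm(z)\ne0\}$ has $w(S'')\ge\alpha\eta L/120$.

The map $(\lambda_\fm)_{\fm\in S''}$ sends $R_{k_1}z$ onto $F_{S''}$. So its kernel $U'$ satisfies $Y_{j+6jk_1}+U'=V$ and $\log|U/U'|=w(S'')$. We continue with $U'$. Since $|V/U|\le|Y_j|$, the process stops after at most $120M/(\alpha\eta)$ steps, provided $k$ is large enough.
\end{proof}

We record the case $V=F_\Sigma$, $Y=\{1\}$. The element $1$ generates this module, so for a bounded $k$:
\begin{equation}\label{ring}
\text{if $w(\Sigma)\le2L$, there is $S\subset\Sigma$ with $\pi_S(R_k)=F_S$ and $\log|\pi_{\Sigma\setminus S}(B)|\le\alpha L$.}
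\end{equation}

\subsection{Separating two sections}
A section has \emph{$S$-height} at most $\ell$ if it has a series of at most $\ell$ sections, each centralized by $P$ and annihilated by $\bigcap_{\fm\in S}\fm$.

\begin{proposition}\label{separate}
Suppose $\pi_S(R_j)=F_S$. Let $X=M_1/M_0$ have $S$-height at most $\ell$, and let $X'=M_2/M_0$ satisfy $\Supp X'\cap S=\emptyset$. If $\tau>0$ and $\epsilon$ is small enough in terms of $j,\ell,\tau$, then
\[
|\df(M_1/M_0)-\df(M_1M_2/M_2)|\le\tau L .
\]
\end{proposition}

\begin{proof}
The two supports are disjoint, so $M_1M_2/M_0=X\times X'$. By additivity we have to bound $|a(M_1M_2/M_1)-a(X')|$. Let $D$ be the projection of $A^2[M_1M_2/M_0]$ to $X'$. Up to a negligible error $\log|D|=a(M_1M_2/M_1)$, and $D\supset A^2[X']$. So it suffices to show that $\log|A^{j'}[X']|\ge\log|D|-\tau L/2$ for a bounded $j'$.

Apply Lemma \ref{inherit} to $F_{S\cup\Supp X'}$, with $Y=\{1\}$ and $U$ the kernel of the projection to $F_S$. We obtain a random $e\in R_{3j}$ which lies in every $\fm\in S$, and which avoids each $\fm\in\Supp X'$ with probability at least $\eta_0/60$. Write $e=\sum\pm t_i$, lift each $t_i$ to $g_i\in A^{3j}$, and define
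\[
\phi_e(y)=\prod_ig_iy^{\pm1}g_i^{-1}.
\]
This word map acts on every section. If $u$ is centralized by $P$ modulo a normal subgroup of $\Gamma$, then $\phi_e(yu)\equiv\phi_e(y)\cdot(eu)$ modulo that subgroup. Hence the $\ell$-th iterate $\Phi_e$ of $\phi_e$ is trivial on $X$. It acts coordinatewise on $X\times X'$, so $\Phi_e(D)\subset A^{j''}[X']$ for a bounded $j''$.

Fix values $e_1,\dots,e_m$ of $e$. Let $y_1,\dots,y_m$ be independent and uniform in $D$, and put
\[
z=\Phi_{e_1}(y_1)\cdots\Phi_{e_m}(y_m)\in A^{mj''}[X'].
\]
Take a $\Gamma$-chief series $X'=X^0>X^1>\cdots$ and let $h_i=\HH(y_1X^i\mid y_1X^{i-1})$, so that $\sum h_i=\log|D|\le2L$. Suppose $e_s$ acts invertibly on $X^{i-1}/X^i$. Given $y_sX^{i-1}$ and the other $y$'s, the coset $zX^{i-1}$ is fixed and $zX^i$ determines $y_sX^i$. Therefore $\HH(zX^i\mid zX^{i-1})\ge h_i$.

Averaging over independent $e_1,\dots,e_m$, we find a choice with
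\[
\HH(z)\ge\big(1-(1-\eta_0/60)^m\big)\log|D|.
\]
A large enough $m$ finishes the proof.
\end{proof}

\section{Proofs of Theorem \ref{module} and Theorem \ref{meta}}

\subsection{Proof of Theorem \ref{module}}
We may assume $\eta\le\eta_0$. Put $\alpha'=\alpha/5$. We construct $\Sigma=S_0\supset S_1\supset\dots\supset S_5$ with $\log|\pi_{S_{i-1}\setminus S_i}(B)|\le\alpha'L$, and take $S=S_5$. The integers $k_i$ below are bounded. Note that $Y_k\subset A^{k(j+2k)}[V]$ for $Y\subset A^j[V]$, so Proposition \ref{cover} applies with $M=2$.

By that proposition there is $S_1$ such that $A^{k_1}[V]$ projects onto $V_{S_1}$. In particular $\log|V_{S_1}|\le2L$. Let $\ell=\lceil2/\alpha'\rceil$, and let $S_2$ consist of the $\fm\in S_1$ for which $V_\fm$ has length at most $\ell$. Then $w(S_1\setminus S_2)\le\alpha'L$. By \eqref{ring} there is $S_3$ with $\pi_{S_3}(R_{k_2})=F_{S_3}$.

The quotient $V/V_{\Supp V\setminus S_3}$ has negligible defect, and $V_{S_3}$ has $S_3$-height at most $\ell$. So Proposition \ref{separate} shows that, for small $\epsilon$, the set $D=A^2[V_{S_3}]$ has density at least $e^{-2\alpha'L/5}$ in $V_{S_3}$. Obtain $S_4$ by removing the ideals that are bad for $D$ in the sense of Lemma \ref{dense}. Their weight $w$ is at most $\alpha'L$.

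The uniform measure on $D$ projects to a $\frac1{10}$-spread measure on $V_{S_4}$. Proposition \ref{cover} gives $S_5$ such that $D_{k_3}\subset V_{S_3}$ projects onto $V_{S_5}$. Finally, choose $f\in R_{k_2}$ congruent to $1$ modulo the ideals in $S_5$ and to $0$ modulo those in $S_3\setminus S_5$. Then $f^\ell$ annihilates $V_{S_3\setminus S_5}$ and is bijective on $V_{S_5}$. Hence $V_{S_5}=f^\ell D_{k_3}\subset A^k[V]$ for a bounded $k\ge\ell$. \qed

\subsection{Proof of Theorem \ref{meta}}\label{secmeta}
Now $P$ is abelian but may be infinite. It is a finitely generated module over $\Z[T]$, which is a Noetherian Jacobson ring. Choose submodules $U_1\supset U_2\supset\cdots$ of finite index such that every submodule of finite index contains one of them. By Krull's intersection theorem $\bigcap U_n$ is trivial.

Let $k$ be given by Theorem \ref{module} for $\alpha=\delta/2$, $\eta=\eta_0^2$ and $j=4$. For large $n$ we have $U_n\cap A^{3k+6}=\{1\}$, so the image of $A$ in $\Gamma/U_n$ satisfies \eqref{setting}. By \eqref{comm} the theorem applies to $V=P/U_n$ and $\Sigma_n=\Supp V$. Let $S_n$ be the resulting set, and let $N_n$ be the set of elements of $A^k\cap P$ whose image lies in $V_{S_n}$. As $U_n\cap A^{3k+6}=\{1\}$, the set $N_n$ is closed under products and under conjugation by $A$. So it is a normal subgroup of $\Gamma$ mapping onto $V_{S_n}$.

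Pass to a subsequence along which $N_n=N$ is constant, and so is the partition of $B$ into fibres of $\pi_{\Sigma_n\setminus S_n}$. Let $T'$ be generated by the quotients $b^{-1}b'$ with $b,b'$ in the same fibre, and let $H$ be its preimage in $\Gamma$. Property (2) of Conjecture \ref{HL} follows from \eqref{cosets}. Since $N\subset A_0^{2k}$, property (3) follows from Lemma \ref{count}.

The group $T'$ acts trivially on all composition factors of each $P/NU_n$. Let $\fm$ be a maximal ideal containing the annihilator of $P/N$. Then $F_\fm$ is a quotient of $P/N$, hence of some $P/NU_n$, so $t-1\in\fm$ for all $t\in T'$. Thus the ideal generated by these $t-1$ lies in the radical of the annihilator, and a power of it kills $P/N$. So $H/N$ is nilpotent. \qed

\section{Proof of Theorem \ref{main}}

In this section $\Gamma$ is finite and $\alpha=\delta/5$. The letter $k$ denotes bounded integers which may increase from line to line.

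\subsection{The graded Lie ring}
Let $P=P_1\ge P_2\ge\cdots$ be the lower central series, and put $\fL_t=P_t/P_{t+1}$. The Lie ring $\fL=\bigoplus\fL_t$ is generated by $\fL_1$, and $T$ acts on it by automorphisms.

For $T'\le T$ write $\fL=\fL^0\oplus\fL^+$. Here $\fL^0$ is the sum of the components $\fL_\fm$ such that $T'$ acts trivially on $F_\fm$, and $\fL^+=\fL^+(T')$ is the sum of the others. For a finite module $V$, every $T'$-composition factor of $V\otimes\fL^0$ occurs in $V$. Hence
\begin{equation}\label{weights}
[\fL^0,\fL^0]\subset\fL^0,\qquad [\fL^+,\fL^0]\subset\fL^+ .
\end{equation}
Longer brackets are left-normed. Put $I=\lceil2/\alpha\rceil$ and $t_0=2^I$.

\begin{lemma}\label{graded}
There is $T'\le T$ such that $B$ meets at most $e^{\alpha L}$ of its cosets, and such that for all $t\le t_0$ the module $\fL_t^+(T')$ lies in $A^k[\fL_t]$ and has primary components of length at most $k$.
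\end{lemma}

\begin{proof}
Start with $T'=T$ and treat $t=1,\dots,t_0$ in turn. Shrinking $T'$ only shrinks $\fL^+$, so it preserves the earlier steps. We will show that the projection of $A^k[\fL_t]$ to $\fL_t^+$ supports a $4^{-t}\eta_0^2$-spread measure. We can then apply Theorem \ref{module}, with $\Sigma=\Supp\fL_t^+$ and with $\alpha/t_0$ in place of $\alpha$, and replace $T'$ by $T'\cap T_{\Sigma\setminus S}$.

For $t=1$ the measure is given by \eqref{comm}. Let $t\ge2$. The brackets $[x,z_1,\dots,z_i]$ with $i\ge0$, $x\in\fL_1^+$ and $z_1,\dots,z_i\in\fL_1^0$ lie in $\fL^+$. The subring they generate is normalized by $\fL_1$, so it is an ideal. The quotient is generated by $\fL_1^0$, so this ideal projects onto $\fL^+$. Consequently $\fL_t^+$ is spanned by the projections of the values of the $2^{t-1}$ bracket maps on
\[
\fL_{t-1}^+\times\fL_1\qquad\text{and}\qquad\fL_{s_1}^+\times\dots\times\fL_{s_m}^+\quad(m\ge2,\ s_1+\dots+s_m=t).
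\]
Pick one of these maps at random and evaluate it at independent arguments. We use the uniform measure on each $\fL_s^+$, and the measure \eqref{comm} on $\fL_1$. By the earlier steps the value lies in $A^k[\fL_t]$.

Let $U$ be a proper submodule of $\fL_t^+$. One of the maps is nonzero modulo $U\oplus\fL_t^0$. If it is of the second kind, then it is nonzero with probability at least $2^{-t}$, being additive in each argument. If it is the first, then the $v\in\fL_1$ with $[\fL_{t-1}^+,v]\subset U\oplus\fL_t^0$ form a proper submodule, and the probability is at least $\eta_0^2/2$.
\end{proof}

\begin{lemma}\label{depth}
Let $T'\le T$ and $c\ge1$. If $\fL_t^+=0$ for $c\le t<2c$, then $\fL_t^+=0$ for all $t\ge c$.
\end{lemma}

\begin{proof}
Suppose $t\ge2c$ is least with $\fL_t^+\ne0$. Consider brackets $[u,x_1,\dots,x_m]$ of degree $t$, where $u\in\fL_c$ and each $x_i$ is a homogeneous element of $\fL^0$ or of $\fL^+$. Choose one with nonzero component in $\fL^+$ and with $m$ least. By the Jacobi identity and the minimality of $m$, permuting the $x_i$ does not change this component.

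Since $u\in\fL^0$, we may assume by \eqref{weights} that $x_1\in\fL^+$. Its degree is less than $t$, hence less than $c$. Then $[u,x_1]$ lies in $\fL^+$ and has degree between $c$ and $2c-1$. So it vanishes, a contradiction.
\end{proof}

Take $T'$ from Lemma \ref{graded}. Multiplying representatives shows that $\prod_{t\le t_0}|\fL_t^+|\le|A^{kt_0}|\le e^{2L}$. So there is $c=2^i$ with $0\le i<I$ such that $\sum_{c\le t<2c}\log|\fL_t^+|\le\alpha L$. Replace $T'$ by the kernel of its action on the composition factors of these modules, a subgroup of index at most $e^{\alpha L}$. By Lemma \ref{depth} we now have $\fL_t^+=0$ for all $t\ge c$.

Apply \eqref{ring} to $\Sigma=\Supp\fL^+$, and put $T''=T'\cap T_{\Sigma\setminus S}$. We have arranged the following.
\begin{enumerate}
\item[(a)] $B$ meets at most $e^{3\alpha L}$ cosets of $T''$.
\item[(b)] $T''$ acts trivially on $F_\fm$ for all $\fm\in\Supp P\setminus S$.
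\item[(c)] $\pi_S(R_k)=F_S$ and $\log|\fL_S|\le2L$.
\item[(d)] $(\fL_t)_S=0$ for $t\ge c$. For $t<c$ the module $(\fL_t)_S$ lies in $A^k[\fL_t]$ and has $S$-height at most $k$.
\end{enumerate}

\subsection{Changing the series}
Call a section \emph{inner} if its support lies in $S$, and \emph{outer} if its support misses $S$.

\begin{lemma}\label{inner}
Let $\tau>0$. If $\epsilon$ is small enough, every inner section $X$ satisfies $|A^2[X]|\ge e^{-\tau L}|X|$.
\end{lemma}

\begin{proof}
For $t<c$ insert the preimage of $(\fL_t)_S$ between $P_t$ and $P_{t+1}$, and then pass directly from $P_c$ to $1$. This gives a series $P=Q_0\ge\dots\ge Q_r=1$ with $r=2c-1$. By (d), each factor is outer, or inner with negligible defect. Refining by this series shows that every inner section has $S$-height at most $rk$.

Write $X=M/M'$. Let $P=E_0\ge\dots\ge E_s=1$, with $s=3r$, be the Schreier refinement of $P\ge M\ge M'\ge1$ by the $Q_i$. Each of its factors is inner or outer, and the outer ones between $M$ and $M'$ are trivial.

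A monotone lattice path from $(0,0)$ to $(r,s)$ defines a series with terms $Q_i\cap E_l$. The factor at a horizontal step embeds in some $Q_{i-1}/Q_i$, and the factor at a vertical step embeds in some $E_{l-1}/E_l$. We label the step inner or outer accordingly. Let $\Delta$ be the sum of the defects at the inner steps. For the path through $(r,0)$, $\Delta$ is negligible. For the path through $(0,s)$, $\Delta\ge\df(X)$ up to a negligible error.

One path is turned into the other by flipping $rs$ unit squares. If both steps of a square have the same label, then $\Delta$ does not change, by additivity. Suppose they have different labels. Let $M_0$ be the smallest group in the square and $M_1,M_2$ the intermediate ones, with $M_1/M_0$ inner. The quotient of the largest group by $M_1M_2$ is both inner and outer, hence trivial. So the flip exchanges $\df(M_1/M_0)$ and $\df(M_1M_2/M_2)$. By (c) and Proposition \ref{separate} it changes $\Delta$ by at most $\tau L/(2rs)$ when $\epsilon$ is small.
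\end{proof}

\subsection{The subgroups $H$ and $N$}
Let $\ell=\lceil2/\alpha\rceil$. Regard the sum of the chief factors of $\Gamma$ in $P$ as a $T''$-module. Each chief factor is isotypic. If some nontrivial simple module $F$ occurs more than $\ell$ times, pass to the kernel of the action on $F$. This subgroup has index less than $|F|$. Meanwhile the sum of $\log|F_\fm|$ over the chief factors with nontrivial action drops by more than $\ell\log|F|$. By (b) and (c) that sum was at most $2L$ initially.

Repeating, we reach $T^*\le T''$ of index at most $e^{\alpha L}$ for which no nontrivial simple module occurs more than $\ell$ times. Let $H$ be the preimage of $T^*$, and let $N$ be the last term of the lower central series of $H$. Then $N\le P$ is normal in $\Gamma$, and $H/N$ is nilpotent. Property (2) of Conjecture \ref{HL} follows from (a) and \eqref{cosets}. By Lemma \ref{count}, applied to $A_0$, property (3) will follow from
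\begin{equation}\label{goal}
\df(N)\le\delta L/2 .
\end{equation}

By (b) and (d), $P_c$ lies in the hypercentre of $H$, so it commutes with $N$. Thus $N$ has class at most $c$. Let $N_1,\dots,N_c$ be its lower central factors.

For a prime $p$ let $\Lambda_p$ be the Hall $p'$-subgroup of the nilpotent group $H/N$. It is normal in $\Gamma/N$. It acts on the $p$-part of $N_j$ through an abelian quotient, because the $p'$-elements of $P$ centralize the Sylow $p$-subgroup of $P$. Coprime action, prime by prime, gives a $\Gamma$-invariant splitting $N_j=N_j^+\oplus N_j^0$. Here $\Lambda_p$ fixes the $p$-part of $N_j^0$, and the $p$-part of $N_j^+$ is generated by the elements $gx-x$ with $g\in\Lambda_p$.

A character of $H/N$ in characteristic $p$ is determined by its restriction to $\Lambda_p$. So $N_j^+$ and $N_j/N_j^0$ are inner, by (b). For the same reason, their primary components have length at most $\ell$ over the commutative ring $\Lambda=\prod_{p\mid|P|}\Z[\Lambda_p^{\mathrm{ab}}]$, whose $p$-th factor acts on $p$-parts. As $N=[N,H]$, we have $N_1=N_1^+$. In particular $N_1$ is generated over $\Lambda$ by $\ell$ elements $x_1,\dots,x_\ell$.

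It remains to treat $Z=N_{j+1}/N_{j+1}^+$ for $1\le j<c$. The commutator induces a bi-additive map $\beta:N_1\times N_j\to Z$ whose values generate $Z$. It vanishes on pairs of coprime order, and on $p$-parts it satisfies $\beta(gx,gy)=\beta(x,y)$ for $g\in\Lambda_p$. Since $N_1=N_1^+$, it factors through $N_1\times V$, where $V=N_j/N_j^0$. The invariance also gives
\begin{equation}\label{balanced}
\beta(N_1,\Lambda y)\subset\beta(N_1,y),\qquad\beta(\Lambda x,V)\subset\beta(x,V).
\end{equation}

Put $\tau=\delta/(18t_0\ell^2)$. Choose $m$ so that $m$ independent trials with success probability $\frac1{10}$ give fewer than $\ell$ successes with probability at most $\tau$. Apply Lemma \ref{inner} with $\tau/m$.

Take $y_1,\dots,y_m$ independent and uniform in $A^2[V]$, and let $V'$ be the $\Lambda$-submodule they generate. By Lemma \ref{dense}, the bad components of $V$ have total size at most $e^{5\ell\tau L/2}$. Each other component lies in $V'$ with probability at least $1-\tau$. As $\log|V|\le2L$, we can fix the $y_s$ so that $\log|V/V'|\le5\ell\tau L$.

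Let $Z'=\sum_s\beta(N_1,y_s)$. By \eqref{balanced}, $Z'\supset\beta(N_1,V')$ and $Z=\sum_i\beta(x_i,V)$. Hence $|Z/Z'|\le|V/V'|^\ell$. The homomorphism
\[
N_1^m\to Z',\qquad(u_s)\mapsto\sum_s\beta(u_s,y_s)
\]
is onto. The $m$-th Cartesian power of $A^2[N_1]$ has density at least $e^{-\tau L}$, and so does its image. That image lies in $A^{8m}[Z]$. Therefore $\df(Z)\le7\ell^2\tau L$ for small $\epsilon$.

Lemma \ref{inner} also gives $\df(N_j^+)\le2\tau L$. Summing over $j$, we get $\df(N)\le9c\ell^2\tau L$. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\appendix
\section{Three Elementary Lemmas}

\begin{lemma}[\cite{BLR93}]\label{BLR}
Let $f$ be a map between finite abelian groups, and suppose $f(x+y)\ne f(x)+f(y)$ for at most a proportion $\theta<1/6$ of the pairs $(x,y)$. Then $f$ agrees with a homomorphism outside a proportion $2\theta$ of the points.
\end{lemma}

\begin{proof}
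Put $f_y(x)=f(x+y)-f(y)$. Fix $x$ and take $y,y'$ independent and uniform. With probability at least $1-2\theta$, both $f(x+y)+f(y')$ and $f(x+y')+f(y)$ equal $f(x+y+y')$, and then $f_y(x)=f_{y'}(x)$. So $f_y(x)$ takes a single value $g(x)$ with probability at least $1-2\theta>2/3$. For any $x,x'$ there is therefore $y$ with $g(x)=f_y(x)$, $g(x')=f_{x+y}(x')$ and $g(x+x')=f_y(x+x')$. Hence $g$ is additive. If $f(x)\ne g(x)$, then additivity of $f$ fails at $(x,y)$ for more than half of all $y$.
\end{proof}

\begin{lemma}[Shearer]\label{shearer}
Let $X$ be a finite nonempty subset of a Cartesian product. Let $J$ be a random set of coordinates containing each one with probability at least $\eta$, and let $X_J$ be the projection of $X$ to $J$. Then $\eta\log|X|\le\mathbb E\log|X_J|$.
\end{lemma}

\begin{proof}
For $x$ uniform in $X$ we have $\log|X_J|\ge\sum_{i\in J}\HH(x_i\mid x_1,\dots,x_{i-1})$. Take expectations.
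\end{proof}

\begin{lemma}\label{dense}
Let $V$ be a finite module over a commutative ring, and let $u$ be uniform on a set $D\subset V$ with $|D|\ge e^{-\lambda}|V|$. Call a maximal ideal $\fm$, with residue field $F_\fm$, \emph{bad} if $u_\fm$ lies in some proper submodule of $V_\fm$ with probability greater than $9/10$. Then $\sum_{\fm\ \mathrm{bad}}\log|F_\fm|\le5\lambda/2$.
\end{lemma}

\begin{proof}
By subadditivity $\sum_\fm(\log|V_\fm|-\HH(u_\fm))\le\lambda$, and every term is nonnegative. A proper submodule of $V_\fm$ has index at least $|F_\fm|$. So for bad $\fm$ the term is at least $\frac9{10}\log|F_\fm|-h(\frac9{10})\ge\frac25\log|F_\fm|$.
\end{proof}

\end{document}
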